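\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innerlem}{Lemma}
\newenvironment{customlem}[1]{\renewcommand\theinnerlem{#1}\innerlem}{\endinnerlem}
\newtheorem{innercor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
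\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\OC}{OC}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\PSS}{PSS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\begin{center}
\textbf{FINITE SPECTRAL DIAMETER\\ AND GENERATION BY THE DIAGONAL}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The spectral norm is conjectured to be unbounded on every closed symplectically aspherical manifold. We prove that the same statement for orbifolds is false, in every even dimension and over every field. In dimension two and characteristic zero we obtain a complete answer: a closed aspherical orbifold has finite spectral diameter if and only if it is a sphere with three cone points. We also bound the spectral norm on closed manifolds whose quantum cohomology has no field factor. For instance, the monotone $S^2\times S^2$ has finite spectral diameter exactly in characteristic two. On a monotone toric manifold, every primitive idempotent yields a Calabi quasimorphism. All these bounds come from one criterion, which asks that the diagonal split-generate the product Lagrangians.
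\end{abstract}

\tableofcontents

\section{Introduction and results}

A closed symplectic manifold $(M,\omega)$ is symplectically aspherical when $\omega$ and $c_1$ both vanish on $\pi_2(M)$. Tori and surfaces of higher genus are the first examples. Dividing such a manifold by a finite group $\Gamma$ of symplectomorphisms gives a symplectically aspherical orbifold $M/\Gamma$. Hamiltonians on this orbifold are the $\Gamma$-invariant Hamiltonians on $M$.

Floer cohomology over a field $k$ attaches a spectral invariant $c(a,H)\in\RR$ to a Hamiltonian $H$ and a nonzero quantum cohomology class $a$ \cite{Sch00,Oh05}. If $\overline H$ generates the inverse of the flow of $H$, the spectral norm is
\[
\gamma(H)=c(1,H)+c(1,\overline H).
\]
It induces a bi-invariant metric on $\Ham(M)$ which bounds Hofer's metric from below. Our subject is the spectral diameter
\[
\diam_\gamma(M/\Gamma)=\sup\{\gamma(H)\mid H\in C^\infty(S^1\times M)\text{ is $\Gamma$-invariant}\},
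\]
written $\diam_\gamma(M)$ when $\Gamma$ is trivial. It depends on $k$ only through its characteristic, so we take $k$ algebraically closed. In characteristic zero, averaging shows that $\gamma(H)$ can also be computed in the $\Gamma$-invariant part of the Floer complex.

Mailhot \cite{Ma22} proved that a Liouville domain has infinite spectral diameter precisely when its symplectic cohomology is nonzero, and pointed out that closed manifolds lack a comparable criterion. The main conjecture in the closed case says that $\diam_\gamma(M)=+\infty$ whenever $M$ is symplectically aspherical; see \cite{BHS21,Ma22,JK26}. It reflects the fact that the known upper bounds on closed manifolds come from holomorphic spheres, through invertibility in quantum cohomology. The goal of this paper is to give an upper bound of a different kind, which needs neither spheres nor invertibility.

\subsection{Main results}

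Our first result settles the finiteness question for aspherical orbifolds of dimension two.

\begin{customthm}{A1}\label{A1}
Let $\Gamma$ be a finite group of symplectomorphisms of a closed connected surface $\Sigma$ of genus at least one, and suppose $\operatorname{char}k=0$. Then $\diam_\gamma(\Sigma/\Gamma)<+\infty$ if and only if $\Sigma/\Gamma$ is a sphere with exactly three cone points.
\end{customthm}

Thus one constant bounds the ordinary spectral norm of all Hamiltonians on the Klein quartic that are invariant under its $168$ automorphisms. The Hamiltonians may depend on time in any way. The next theorem shows that the orbifold version of the conjecture fails in all even dimensions and all characteristics.

\begin{customthm}{A2}\label{A2}
Let $\Gamma=(\ZZ/4)^n$ act on $T^{2n}=(\CC/\ZZ[i])^n$ by multiplying the coordinates by powers of $i$, and let $\omega=\sum_j a_j\,dx_j\wedge dy_j$ with $a_j>0$. Then, over every field,
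\[
\diam_\gamma(T^{2n}/\Gamma)<+\infty .
\]
In characteristic zero, the same holds for every product of the orbifolds of finite diameter in Theorem \ref{A1}.
\end{customthm}

The proofs take place in $M\times\overline M$, where $\overline M=(M,-\omega)$. Let $\Delta_g$ be the graph of $g\in\Gamma$ and put $\Delta_\Gamma=\bigcup_g\Delta_g$. For a closed set $Z$, define
\[
\kappa(a,Z)=\sup\{c(a,F)\mid F\text{ vanishes on }S^1\times Z\}.
\]
For $a=1$ this is a spectral capacity of the complement of $Z$.

\begin{customlem}{B}\label{B}
We have $\diam_\gamma(M/\Gamma)\le\kappa(1,\Delta_\Gamma)$.
\end{customlem}

We deduce the finiteness of this capacity from a condition on the Fukaya category which does not mention the action filtration. Call a finite subcategory $\cF$ \emph{diagonally generated} if the graph bimodules of the elements of $\Gamma$ split-generate exactly the perfect $\cF$-bimodules (Definition \ref{def:dg}). Homological smoothness says that the diagonal can be built from products. We require in addition that products can be built from the graphs.

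\begin{customthm}{C}\label{C}
Let $M$ be closed and connected, and either symplectically aspherical or simply connected and monotone. Suppose its Fukaya category contains a diagonally generated subcategory $\cF$. Let $e\in\QH^*(M)$ be a primitive idempotent acting nontrivially on the Floer cohomology of some object of $\cF$. Then
\[
\sup\{c(e,H)+c(e,\overline H)\mid H\text{ is $\Gamma$-invariant}\}<+\infty .
\]
In the aspherical case $e=1$, and moreover $\kappa(1,\Delta_\Gamma)<+\infty$.
\end{customthm}

The hypothesis holds when the mirror of $M/\Gamma$ is an isolated hypersurface singularity. This is what singles out three cone points in Theorem \ref{A1}.

\subsection{What is already known}

Entov and Polterovich bounded $\gamma$ on $\CC P^n$ \cite{EP03}. Their argument bounds $c(e,H)+c(e,\overline H)$ whenever $e$ is the unit of a field factor of quantum cohomology \cite{EP08}. In particular, the diameter is finite if every nonzero homogeneous quantum class is invertible. Alizadeh, Atallah, Cant and Shang apply this to Grassmannians \cite{AACS25}. To our knowledge, all closed manifolds previously known to have finite spectral diameter arise in this way. The coefficients matter, since Kawamoto and Shelukhin showed that the diameter of $\CC P^n$, $n\ge2$, is infinite over $\ZZ$ \cite{KS23}.

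The diameter is infinite when some nonconstant autonomous Hamiltonian has no nonconstant contractible periodic orbit \cite{KiSh21}. It is also infinite when an aspherical manifold contains an incompressible Liouville domain with nonzero symplectic cohomology, which covers $M\times\overline M$ for aspherical $M$ \cite{Ma22}. Further cases, obtained from disjoint heavy sets, appear in \cite{Su24,FZ25}.

Several ideas used below are due to others. Passing from a Hamiltonian diffeomorphism to a product map on the square of $M$ is a key step in \cite{BHS21}. Fukaya, Oh, Ohta and Ono showed that the open-closed map detects superheaviness \cite{FOOO19}; see \cite[Theorem 30.14]{AFOOO26} for unions of Lagrangians. Proposition \ref{prop:oc} is the non-homogenized form of that principle. The way we use smoothness follows Ganatra \cite{Ga16} and Sanda \cite{Sa21}. That every nonzero matrix factorization of an isolated singularity is a split-generator follows from work of Takahashi \cite{Ta10}; see also \cite{Dy11,BFK12}. Evans and Lekili built product Lagrangians from the diagonal in the presence of a Hamiltonian group action \cite{EL19}. What we add is that this direction of generation bounds the spectral norm, and that it occurs for aspherical orbifolds.

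\subsection{The spectral diameter of monotone manifolds}

Theorem \ref{C} also gives new results when $\Gamma$ is trivial. Let $M$ be monotone with minimal Chern number $N$, and let $k_0$ be the prime field of $k$. Write $\QH^0(M;k_0)$ for the degree zero part of the quantum cohomology $H^*(M;k_0)[q^{\pm1}]$, where $\deg q=2N$.

\begin{customthm}{D}\label{D}
Let $M$ be closed, simply connected and monotone. Let $L\subset M$ be a monotone Lagrangian torus whose disc potential has an isolated critical point $\rho\in H^1(L;k^\times)$, possibly degenerate.
\begin{enumerate}
\item If a primitive idempotent $e$ acts nontrivially on the Floer cohomology of $(L,\rho)$, then $c(e,H)+c(e,\overline H)$ is bounded. The homogenization of $c(e,\cdot)$ is then, up to a constant factor, a Calabi quasimorphism on $\widetilde{\Ham}(M)$.
\item If $\QH^0(M;k_0)$ is a local ring, then $\diam_\gamma(M)<+\infty$.
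\end{enumerate}
\end{customthm}

The quantum cohomology of a monotone toric manifold can fail to be semisimple, even over $\CC$ \cite{OT09}. Theorem \ref{D} treats all of its local factors alike.

\begin{customcor}{E}\label{E}
On a closed monotone toric manifold, every primitive idempotent of quantum cohomology yields a Calabi quasimorphism. If $\QH^0(M;k_0)$ is local, the spectral diameter is finite.
\end{customcor}

\begin{customcor}{F}\label{F}
Let $m\ge2$. The monotone product $(\CC P^n)^m$ has finite spectral diameter if $n+1$ is a power of $\operatorname{char}k$. The monotone product $(S^2)^m$ has finite spectral diameter if and only if $\operatorname{char}k=2$.
\end{customcor}

In the finite cases of Corollary \ref{F}, quantum cohomology has no field factor.

\subsection{What remains open}

We do not settle the conjecture for aspherical \emph{manifolds}. Theorem \ref{A2} shows that a proof of it must use the absence of orbifold points. On the other hand, our criterion cannot disprove it. If an aspherical $M$ had $\kappa(1,\Delta)<+\infty$ for its diagonal $\Delta$, then Lemmas \ref{B} and \ref{lem:prod} would bound the diameter of $M\times\overline M$, contrary to \cite[Corollary E]{Ma22}. We also do not know whether locality is necessary in Corollary \ref{E}.

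\section{Spectral invariants and spectral norm}

From now on, symplectic manifolds are closed and connected, and are either symplectically aspherical or simply connected and monotone.

\subsection{Spectral invariants}

Let $\Lambda$ be the Novikov field of series $\sum a_iT^{s_i}$ with $a_i\in k$, $s_i\in\RR$ and $s_i\to+\infty$, and let $\nu$ be its valuation. We write $\QH^*(M)$ for $H^*(M;\Lambda)$ with the quantum product. Complexes are $\ZZ/2$-graded unless we say otherwise. The sign conventions for actions are those of \cite{Ma22}.

For nondegenerate $H$, the complex $\CF^*(H)$ is spanned over $\Lambda$ by the contractible $1$-periodic orbits. In every Floer-theoretic operation, a solution $u$ is counted with weight $T^{E(u)}$, where $E(u)$ is its topological energy. The \emph{level} of a cochain is
\[
\ell\Big(\sum_x\lambda_x\,x\Big)=\max_x\big(-\nu(\lambda_x)\big).
\]
The same formula defines the level of Lagrangian Floer cochains and of their tensor products.

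Suppose the Hamiltonian term on a domain $S$ has curvature $R$. We call $\|R\|=\int_S\max_M|R|$ its \emph{total curvature}. Since geometric energy is nonnegative,
\begin{equation}\label{eq:energy}
E(u)\ge-\|R\| .
\end{equation}
So an operation raises the level by at most the supremum of $\|R\|$ over its domains.

For $0\ne a\in\QH^*(M)$, put
\[
c(a,H)=\inf\{\ell(z)\mid z\in\CF^*(H)\text{ is a cocycle representing }\PSS(a)\},
\]
and extend to all $H$ by continuity. This is the usual spectral invariant, with the action recorded by the exponent of $T$. The following properties can be found in \cite{Sch00,Oh05,EP09,LZ18}.

\begin{prop}\label{prop:c}
Whenever the classes involved are nonzero, the following hold.
\begin{itemize}
\item \emph{[Continuity]} $c(a,H)-c(a,K)\le\int_0^1\max(K_t-H_t)\,dt$.
\item \emph{[Triangle inequality]} $c(ab,H\#K)\le c(a,H)+c(b,K)$.
\item \emph{[Sums]} $c(a+b,H)\le\max\{c(a,H),c(b,H)\}$.
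\item \emph{[Product formula]} On a product, $c(a\otimes b,H\oplus K)=c(a,H)+c(b,K)$.
\item \emph{[Spectrality]} If $M$ is aspherical, $c(1,H)$ is the action of a contractible $1$-periodic orbit. It equals $-\min H$ when $H$ is autonomous and $C^2$-small.
\item \emph{[Lagrangian control]} If a monotone Lagrangian $L$ has nonzero Floer cohomology for some rank one local system, then $c(1,H)\ge-\max_{S^1\times L}H$.
\end{itemize}
\end{prop}

In the aspherical case $\gamma(H)$ depends only on the time-one map. In the monotone case, another Hamiltonian with the same time-one map changes $\gamma$ by at most $c(s,0)+c(s^{-1},0)$, for a Seidel element $s$. This quantity is uniformly bounded, because $s$ and $s^{-1}$ are homogeneous of opposite degrees. Hence $\diam_\gamma(M)$ is finite exactly when the spectral metric on $\Ham(M)$ is bounded.

\subsection{The capacity of the complement of the diagonal}

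We give $\overline M$ the background class $w_2(M)$, so that graphs in $M\times\overline M$ are relatively spin. The substitution $t\mapsto-t$ identifies the Floer complex of $-H$ on $\overline M$ with that of $-H_{-t}$ on $M$. The latter Hamiltonian has the same spectral invariants as $\overline H$. A possible sign $(-1)^{c_1}$ on spheres is absorbed, by monotonicity, in an automorphism $T^s\mapsto\chi(s)T^s$ of $\Lambda$, where $\chi\colon\RR\to k^\times$ is a character. Such an automorphism preserves $\nu$.

We obtain a ring isomorphism $\QH^*(\overline M)\to\QH^*(M)$, $b\mapsto b^*$, with $c(b,-H)=c(b^*,\overline H)$. If $H$ is $\Gamma$-invariant, then $F_t(x,y)=H_t(x)-H_t(y)$ vanishes on $\Delta_\Gamma$. The product formula therefore gives
\begin{equation}\label{eq:diag}
c(a,H)+c(b^*,\overline H)=c(a\otimes b,F)\le\kappa(a\otimes b,\Delta_\Gamma).
\end{equation}
The case $a=b=1$ proves Lemma \ref{B}.

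\begin{lem}\label{lem:prod}
For closed subsets $Z_i$ of aspherical manifolds $X_i$, we have
\[
\kappa(1,Z_1\times Z_2)\le\kappa(1,Z_1)+\kappa(1,Z_2).
\]
\end{lem}

\begin{proof}
Choose smooth functions $f_i\ge0$ with zero sets $Z_i$. Let $F$ vanish on $S^1\times Z_1\times Z_2$ and let $\varepsilon>0$. By compactness, $F\ge-\varepsilon-A(f_1\oplus f_2)$ for large $A$. Continuity and the product formula give
\[
c(1,F)\le\varepsilon+c(1,-Af_1)+c(1,-Af_2)\le\varepsilon+\kappa(1,Z_1)+\kappa(1,Z_2).\qedhere
\]
\end{proof}

\section{Fukaya categories and the open-closed map}

\subsection{Conventions and standard properties}

A \emph{brane} is a closed oriented Lagrangian with a relative spin structure and a rank one local system over $k$. In the aspherical case we require $\omega$ to vanish on discs with boundary on it. In the monotone case we require it to be monotone, and the objects of one category must have the same count of Maslov $2$ discs. Fukaya categories are defined over $\Lambda$ by consistent perturbation data, as in \cite{Se08,Sh16}. For such data the total curvature is bounded on discs with a given number of inputs; see \cite{BCS21}.

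We write $\gen{\,\cdot\,}$ for the closure of a set of objects under shifts, cones and direct summands. A bimodule is \emph{perfect} if it lies in the closure of the Yoneda bimodules. A category is \emph{smooth} if its diagonal bimodule is perfect.

Let $\cF$ be a full subcategory of the Fukaya category of $M$ with finitely many objects, not all of them zero. A symplectomorphism $g$ has the \emph{graph bimodule} $\cF_g(K,K')=\CF^*(gK,K')$.

\begin{defn}\label{def:dg}
We say that $\cF$ is \emph{diagonally generated}, with respect to $\Gamma$, if $\gen{\cF_g\mid g\in\Gamma}$ is the category of perfect $\cF$-bimodules.
\end{defn}

Since $\cF_{\mathrm{id}}$ is the diagonal bimodule, such a category is smooth.

Put $X=M\times\overline M$. Let $\cP$ be the full subcategory of the Fukaya category of $X$ on the products $K\times K'$ of objects of $\cF$. Let $\cG$ be the full subcategory on the graphs $\Delta_g$. All these branes have disc count zero. We use three known facts.

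\begin{itemize}
\item[\textbf{F1}] \emph{Duality} \cite[Section 2]{Sh16}, \cite{Ga16}. In the split-closed derived Fukaya category, $\Hom^*(Y,Y')$ is finite-dimensional and is dual to $\Hom^*(Y',Y)$, up to shift.

\item[\textbf{F2}] \emph{The open-closed map} \cite[Section 2]{Sh16}, \cite{Ga16}. Each full subcategory $\mathcal A$ has a map of $\QH^*(X)$-modules $\OC\colon\HH_*(\mathcal A)\to\QH^*(X)$, compatible with inclusions. Its restriction to $\HF^*(Y,Y)$ is dual to the unital action $\CO^0\colon\QH^*(X)\to\HF^*(Y,Y)$. Up to sign, $\OC$ takes the Mukai pairing to the intersection pairing. The Mukai pairing is nondegenerate when $\mathcal A$ is smooth \cite{Shk13}.

\item[\textbf{F3}] \emph{Quilted strips} \cite{MWW18,AS10,Ga13}; see also \cite[Section 5]{MW18}. There is an $A_\infty$-functor $\mathbf M$ from $\cP\cup\cG$ to $\cF$-bimodules. The values of $\mathbf M(Y)$ are the complexes $\CF^*(K\times K',Y)$. The functor sends products to Yoneda bimodules and $\Delta_g$ to $\cF_g$, up to shift. By the Yoneda lemma, it induces isomorphisms on morphisms whose source lies in $\cP$.
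\end{itemize}

In our settings these constructions need only classical transversality. For aspherical branes no bubbling occurs, and the weights $T^{E(u)}$ make all sums converge.

\subsection{A uniform bound from the open-closed map}

The next proposition turns an unfiltered statement into an action estimate. We give a proof because we need it in every characteristic, with a constant that does not depend on a neighborhood of the Lagrangians.

\begin{prop}\label{prop:oc}
Let $\mathcal A$ be the full subcategory on branes $L_1,\dots,L_r\subset X$. If $a\ne0$ lies in $\OC(\HH_*(\mathcal A))$, then $\kappa(a,L_1\cup\dots\cup L_r)<+\infty$.
\end{prop}

\begin{proof}
Write $a=\OC[\alpha]$ for a Hochschild cycle $\alpha$. Let $F_1,F_2,\dots$ be any sequence of Hamiltonians vanishing on all the $L_i$. It suffices to bound $c(a,F_j)$ independently of $j$.

STEP 1. \emph{A flat Hamiltonian term.} We view $\OC$ as a map to Hamiltonian Floer cohomology. Its domains are discs $S$ with boundary punctures and one interior puncture. Choose maps $\theta\colon S\to S^1$ that equal the coordinate $t$ on the cylindrical end. We require them to be locally constant on the strip-like ends and necks, and constant on disc components without the interior puncture. Two such maps differ by a real function that vanishes on the cylindrical end, so the choices form a convex set. Hence they can be made consistently, by induction on the number of punctures.

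The Hamiltonian term $F_j(\theta,\cdot)\,d\theta$ is pulled back from $S^1$, so its curvature is zero. It vanishes on the strip-like ends, on the components without the interior puncture, and along every $L_i$. Adding it to perturbation data for $\OC$ thus gives perturbation data for $\OC$ on the same $A_\infty$-category, with a different Hamiltonian at the output.

STEP 2. \emph{Small perturbations.} Add a second copy $L_i'$ of each object $L_i$. Fix consistent Hamiltonian terms for the doubled collection which are the given ones when all labels are unprimed, and which are zero when all labels are primed. These terms are degenerate. For each $j$, a small generic perturbation, trivial when all labels are unprimed, defines a category $\mathcal A_j\supset\mathcal A$. We take it so small that the following hold.
\begin{itemize}
\item[(a)] For each $d$, the total curvature on discs with $d$ inputs is bounded independently of $j$. The Hamiltonians in the Floer data are $C^2$-bounded independently of $j$.
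\item[(b)] On the primed objects, $\OC$ has regular data with Hamiltonian term of the form $F_j(\theta,\cdot)\,d\theta+K_j$, whose total curvature is at most $1$ on discs with at most $j$ inputs. The output Hamiltonian $F_j'$ is nondegenerate, and $|F_j'-F_j|\le1$.
\end{itemize}
Condition (b) can be met because $F_j$ is fixed before the perturbation is chosen. By Step 1 the curvature tends to zero with $K_j$, and $K_j$ can be made small together with the primed data.

STEP 3. \emph{Transport of the cycle.} Define a category $\mathcal A_\infty$ with objects $L_i$ and $L_i'$. A morphism from $Y$ to $Y'$ is a sequence
\[
(z_j)_{j\ge1},\qquad z_j\in\mathcal A_j(Y,Y'),\qquad \sup_j\ell(z_j)<+\infty .
\]
By (a) and \eqref{eq:energy}, the termwise operations make $\mathcal A_\infty$ an $A_\infty$-category over $\Lambda$.

In each $\mathcal A_j$, once-punctured discs define the units and the continuation elements between $L_i$ and $L_i'$. Standard homotopies show that the former are cohomological units and that the latter are mutually inverse. They are counts over finitely many compactified families of surfaces. By (a), the Hamiltonian terms on these families can be chosen with total curvature bounded independently of $j$. So all these elements and homotopies exist in $\mathcal A_\infty$. Thus $\mathcal A_\infty$ is cohomologically unital, and $L_i\cong L_i'$ in it.

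The inclusion of the primed objects in $\mathcal A_\infty$ is therefore a quasi-equivalence, and it induces an isomorphism on Hochschild homology. Constant sequences turn $\alpha$ into a cycle of $\mathcal A_\infty$. This cycle is homologous to a cycle $\alpha'$ involving only primed objects. Now $\alpha'$ is a \emph{finite} sum of tensor products of bounded sequences. Hence its image $\alpha_j'$ in the Hochschild complex of $\mathcal A_j$ has at most $d_0$ inputs and level at most $C_0$, with $d_0$ and $C_0$ independent of $j$. Moreover, $\alpha_j'$ is homologous to $\alpha$ in that complex.

STEP 4. \emph{The estimate.} Let $j\ge d_0$, and apply the chain map in (b) to $\alpha_j'$. On homology, $\OC$ does not depend on its perturbation data. So we obtain a cocycle in $\CF^*(F_j')$ representing $\PSS(a)$. By \eqref{eq:energy} its level is at most $C_0+1$. Continuity gives $c(a,F_j)\le C_0+2$.
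\end{proof}

\section{Diagonal generation}

\subsection{Isolated hypersurface singularities}

Let $W\in\Lambda[[x_1,\dots,x_m]]$ vanish at the origin and have an isolated critical point there, meaning that its Jacobian ring is nonzero and finite-dimensional. Let $\Lambda^{\mathrm{st}}$ be the Koszul matrix factorization of $W$ that stabilizes the residue field. Denote its endomorphism dg algebra by $A_W$.

\begin{lem}\label{lem:mf}
In the derived category of $A_W$-bimodules, $\gen{A_W}=\gen{A_W\otimes A_W}$.
\end{lem}

\begin{proof}
We first recall why $\gen{N}=\gen{\Lambda^{\mathrm{st}}}$ for every noncontractible matrix factorization $N$ of finite rank \cite{Ta10,Dy11}. Let $N(x_1,\dots,x_m)$ be the iterated cone of multiplication by the variables. It lies in $\gen N$ and stabilizes the complex $N/(x_1,\dots,x_m)N$. It is therefore a sum of shifts of $\Lambda^{\mathrm{st}}$, and the sum is nonempty by Nakayama's lemma.

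Conversely, for large $r$ each $x_i^r$ lies in the Jacobian ideal, so it acts null-homotopically on every factorization. Thus $N$ is a summand of $N(x_1^r,\dots,x_m^r)$, which is an iterated extension of copies of $N(x_1,\dots,x_m)$.

Apply this to $W(x)-W(y)$, which also has an isolated critical point. Its stabilized residue field has endomorphism algebra $A_W\otimes A_W^{\mathrm{op}}$. Taking morphisms out of this object defines an exact functor to $A_W$-bimodules. The functor sends the stabilized residue field to $A_W\otimes A_W$, and the stabilized diagonal to $A_W$ up to shift \cite[Section 6]{Dy11}. These two factorizations have the same closure, and hence so do their images.
\end{proof}

\subsection{Spheres with three cone points}

Let $O$ be a sphere with cone points of orders $a,b,c\ge2$, where $\frac1a+\frac1b+\frac1c\le1$. By Moser's argument, its area forms are all equivalent up to scale. View $O$ as the double of a triangle. Seidel's immersed curve $\mathbb L\subset O$ \cite{Se11} visits the midpoints of the three sides in cyclic order, changing face each time.

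In the universal cover of $O$, a lift of $\mathbb L$ follows the gallery of triangles given by the powers of a Coxeter element. These powers are reduced \cite{Sp09}, so the lift is an embedded line. By \cite{Sc78} there is then a finite normal cover $\Sigma\to O$ by a smooth surface in which all the components $L_1,\dots,L_r$ of the preimage of $\mathbb L$ are embedded. It can be chosen to dominate any given finite cover. The curves $L_i$ are noncontractible, and the deck group $\Gamma$ permutes them transitively, preserving their orientations.

Take $k=\CC$. Let $\cF$ be the full subcategory on the $L_i$, with the brane structures used in \cite{CHL17}, and put $B=\bigoplus_{i,j}\cF(L_i,L_j)$. In the equivariant model of that paper $\Gamma$ acts strictly on $B$, and the Floer algebra of $\mathbb L$ is the invariant part $B^\Gamma$. We need only the following part of mirror symmetry for $O$.

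\begin{thm}[\cite{CHL17}]\label{thm:chl}
The algebra $B^\Gamma$ is quasi-isomorphic to $A_W$, for a series $W\in\Lambda[[x,y,z]]$ with an isolated critical point at the origin.
\end{thm}

The leading terms of $W$ are nonzero multiples of $xyz$, $x^a$, $y^b$ and $z^c$. Its Jacobian ring is computed in \cite{ACHL20}.

\begin{prop}\label{prop:triangle}
The category $\cF$ is diagonally generated with respect to $\Gamma$.
\end{prop}

\begin{proof}
Replace $B$ functorially by a quasi-isomorphic dg algebra, so that $\Gamma$ still acts. Put
\[
A=B^\Gamma,\qquad C=B\rtimes\Gamma,\qquad p=\frac1{|\Gamma|}\sum_{g\in\Gamma}g .
\]
Then $pCp\cong A$, and both $Cp$ and $pC$ are isomorphic to $B$ as one-sided $B$-modules. As a $B$-bimodule, $C$ is the sum of the graph bimodules $B_g$. Tensor products below are derived. Set $N=Cp\otimes_ApC$. Theorem \ref{thm:chl} and Lemma \ref{lem:mf} give, among $C$-bimodules,
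\begin{equation}\label{eq:N}
\gen N=\gen{Cp\otimes pC}.
\end{equation}

STEP 1. \emph{$N$ is a summand of $C$.} Let $Q$ be the cone of the multiplication $N\to C$. Then $pQp$ is acyclic. Integration over the oriented curves $L_i$ is a $\Gamma$-invariant functional $\tau$ on $H^*(B)$. By Floer-theoretic Poincar\'e duality, the pairing $(u,v)\mapsto\tau(uv)$ is nondegenerate. Being invariant, $\tau$ defines maps of one-sided $C$-modules $Cp\to(pC)^\vee$ and $pC\to(Cp)^\vee$, up to shift. By nondegeneracy they are quasi-isomorphisms. Consequently
\[
\Hom^*(Q,Cp\otimes pC)\cong H^*(pQp)^\vee=0 .
\]
By \eqref{eq:N}, the connecting map $Q\to N[1]$ vanishes. So $N$ is a summand of $C$.

Now restrict to $B$-bimodules. We find that $N$ is a summand of $\bigoplus_gB_g$, and that $\gen N=\gen{B\otimes B}$. Thus every perfect bimodule lies in $\gen{B_g\mid g\in\Gamma}$.

STEP 2. \emph{The bimodules $B_g$ are perfect.} The bimodule $N$ is nonzero and perfect, and $H^*(B)$ is finite-dimensional. So $N$ has a summand $N_0$ whose ring of even endomorphisms is local. The identity of $N_0$ is a sum of composites $N_0\to B_g\to N_0$, and one of them must be invertible. Hence $N_0$ is a summand of some $B_g$.

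After twisting one side by $g^{-1}$, we obtain a nonzero idempotent $z\in\HH^0(B)$ which, as an endomorphism of $B$, factors through a perfect bimodule. An idempotent of $\HH^0(B)$ acts on each $\HF^0(L_i,L_i)=\Lambda$ by $0$ or $1$. If it acts by $0$ for all $i$, the corresponding summand of $B$ is acyclic and the idempotent is zero. So $z$ acts by $1$ on some $L_i$.

Since $\Gamma$ is transitive on the $L_i$, the idempotent $\prod_g(1-g\cdot z)$ acts by $0$ on all of them, and therefore vanishes. Expanding the product shows that the identity of $B$ factors through a perfect bimodule. Thus $B$ is perfect, and so are its twists $B_g$.
\end{proof}

\subsection{The square torus}

For the rotation of order four we give a direct argument, which is independent of Theorem \ref{thm:chl} and works in every characteristic. Let $\cF$ consist of the horizontal and vertical circles through the origin of $\CC/\ZZ[i]$, with the nontrivial spin structures. It can be $\ZZ$-graded. By arithmetic mirror symmetry \cite{LPe12,LPo17}, its split-closed derived category is $D^b(E)$, where $E$ is the Tate elliptic curve over $\Lambda$. In particular $\cF$ is smooth, and its perfect bimodules form $D^b(E\times E)$.

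\begin{prop}\label{prop:square}
Over every field $k$, the category $\cF$ is diagonally generated with respect to $\ZZ/4$.
\end{prop}

\begin{proof}
A set of perfect bimodules split-generates if and only if its right orthogonal among all bimodules is zero. This can be checked after extending scalars, so we work over an algebraic closure of $\Lambda$. We may also work with the $\ZZ$-grading.

Multiplication by $i$ permutes the two circles up to shift, so it defines an autoequivalence $R$ of $D^b(E)$. We must show that the kernels of the powers of $R$ split-generate $D^b(E\times E)$. This property is unchanged if $R$ is conjugated, inverted or shifted.

STEP 1. \emph{A normal form for $R$.} Let $D$ be a line bundle of degree two on $E$, and let $\iota$ be the involution of the associated double cover $E\to\mathbb P^1$. In this proof, $\Delta$ and $\Delta'$ denote the diagonal and the graph of $\iota$ in $E\times E$. Write $\cO(m,n)=D^m\boxtimes D^n$.

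Let $\Phi$ be the functor with kernel $P=\cO(1,0)(-\Delta)$. It is an equivalence, because $\Phi(\cdot)=T_{\cO}(\,\cdot\otimes D)[-1]$, where $T_{\cO}$ is the spherical twist. This formula gives
\[
\cO_x\mapsto\cO(-x)\mapsto\cO_{\iota x}[-1],\qquad
\cO\mapsto D^{-1}\mapsto\cO[-1].
\]
Hence $\Phi^2\cong\iota_*[-1]$.

Autoequivalences act on rank and degree through a surjection onto $SL_2(\ZZ)$. Its kernel consists of the even shifts of elements of $\Aut(E)\ltimes\Pic^0(E)$ \cite{Or02}. The $j$-invariant of $E$ is neither $0$ nor $1728$, so the latter group is $V\rtimes\{1,\iota\}$ with $V=E\times\Pic^0(E)$.

Both $R^2$ and $\Phi^2$ act on rank and degree by $-1$. The square roots of $-1$ in $SL_2(\ZZ)$ are conjugate up to sign. After conjugating and shifting $R$, we thus have $R=\Phi v$ or $R=\Phi\iota v$ with $v\in V$. Since $\Phi\iota$ is a shift of $\Phi^{-1}$, we may assume that $R=\Psi v$ with $\Psi=\Phi^{\pm1}$.

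Let $\sigma(w)=\Psi^{-1}w\Psi$ for $w\in V$. Then $\sigma^2=-1$, so $(1-\sigma)(1+\sigma)=2$ and $\sigma-1$ is onto. Since $w\Psi w^{-1}=\Psi\circ(\sigma(w)-w)$, the functor $R$ is conjugate to $\Psi$. We may therefore replace $R$ by $\Phi$.

STEP 2. \emph{A product kernel.} Let $\mathcal T$ be the closure of the kernels of the powers of $\Phi$. It contains $\cO_\Delta$, $P$ and $\cO_{\Delta'}$. Choose a basis $s_1,s_2$ of $H^0(D)$, and let $(x,y)$ denote a point of $E\times E$. The row $(s_1(x),s_2(x))$ gives an exact sequence
\[
0\to\cO\to\cO(1,0)^{\oplus2}\to\cO(2,0)\to0 .
\]
Let $\mathcal V\subset\cO(1,0)^{\oplus2}$ be the preimage of $\cO(2,0)(-\Delta)$. Restricting the sequence to $\Delta$ gives
\[
0\to P^{\oplus2}\to\mathcal V\to\cO_\Delta\to0 ,
\]
so $\mathcal V\in\mathcal T$.

The column $(s_2(y),-s_1(y))$ defines a map $\cO(1,-1)\to\cO(1,0)^{\oplus2}$. Its composite with the row is $s_1(x)s_2(y)-s_2(x)s_1(y)$, whose divisor is $\Delta+\Delta'$. So $\cO\oplus\cO(1,-1)$ injects into $\mathcal V$, with cokernel
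\[
\cO(2,0)(-\Delta)|_{\Delta'}\cong\cO(1,-1)(\Delta')|_{\Delta'}\cong\cO_{\Delta'} .
\]
The last isomorphism holds because $\iota^*D\cong D$ and $\Delta'$ has trivial normal bundle. It follows that $\cO\oplus\cO(1,-1)$, and hence $\cO$, lies in $\mathcal T$.

Finally, $\mathcal T$ is closed under composition with $\Phi$ on either side. It therefore contains $(\cO\oplus D)\boxtimes(\cO\oplus D^{-1})$. The exact sequences $0\to D^{m-1}\to(D^m)^{\oplus2}\to D^{m+1}\to0$ then show that it contains every $\cO(m,n)$. As $\cO(1,1)$ is ample, $\mathcal T=D^b(E\times E)$.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{C}}

By \textbf{F3}, the functor $\mathbf M$ identifies $\gen\cP$ with the category of perfect $\cF$-bimodules. Thus $\cP$ is Morita equivalent to $\cF\otimes\cF^{\mathrm{op}}$, and is smooth.

STEP 1. \emph{The graphs split-generate the products.} Over a smooth category, every module with finite-dimensional cohomology is perfect. Applying this to the $\cP$-module $\CF^*(\,\cdot\,,\Delta_g)$ gives an exact triangle
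\[
Y_g\to\Delta_g\to Z_g\to Y_g[1],\qquad Y_g\in\gen\cP,\qquad\Hom^*(\cP,Z_g)=0 .
\]
By \textbf{F1} the last arrow is zero, so $Y_g$ is a summand of $\Delta_g$. By \textbf{F3} the bimodule $\mathbf M(Z_g)$ is acyclic, so $\mathbf M(Y_g)\cong\cF_g$ up to shift. Since $\cF$ is diagonally generated, the $Y_g$ split-generate $\gen\cP$.

Hence $\cP\subset\gen\cG$. Morita invariance of Hochschild homology gives
\begin{equation}\label{eq:I}
I:=\OC(\HH_*(\cP))\subset\OC(\HH_*(\cP\cup\cG))=\OC(\HH_*(\cG)).
\end{equation}

STEP 2. \emph{An idempotent in $I$.} By \textbf{F2}, $I$ is an ideal on which the intersection pairing is nondegenerate. Therefore $\QH^*(X)=I\oplus I^\perp$ is a decomposition into ideals, and each primitive idempotent lies in one of the two.

Choose $K\in\cF$ on which $e$ acts nontrivially. Choose a primitive idempotent $b\in\QH^*(\overline M)$ acting nontrivially on $K\subset\overline M$. We claim that $e\otimes b$ is primitive. In the aspherical case it is the unit of the local ring $H^*(X;\Lambda)$. In the monotone case, rescaling classes by powers of $T$ shows that both quantum cohomology rings are extended from $k$. As $k$ is algebraically closed, their local factors have residue field $\Lambda$. A tensor product of two such factors is again local, which proves the claim.

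By the K\"unneth formula, $\CO^0(e\otimes b)\ne0$ on $K\times K$. By the duality in \textbf{F2}, $e\otimes b$ then pairs nontrivially with an element of $I$. So $e\otimes b\notin I^\perp$, and hence $e\otimes b\in I$.

STEP 3. \emph{The bound.} By \eqref{eq:I} and Proposition \ref{prop:oc}, the number $\kappa=\kappa(e\otimes b,\Delta_\Gamma)$ is finite. This already proves the aspherical case, by Lemma \ref{B}.

In general, let $H$ be $\Gamma$-invariant. Then so is $\overline H$. Apply \eqref{eq:diag} to both and add the results:
\[
\big(c(e,H)+c(e,\overline H)\big)+\big(c(b^*,H)+c(b^*,\overline H)\big)\le2\kappa .
\]
Since $b^*$ is an idempotent, the triangle inequality bounds the second bracket below by $c(b^*,0)$. The first bracket is therefore at most $2\kappa-c(b^*,0)$. \qed

\subsection{Proof of Theorem \ref{A1}}

Suppose that $O=\Sigma/\Gamma$ is a sphere with three cone points. Its orbifold Euler characteristic is nonpositive, and we may take $k=\CC$. Choose a normal cover $\Sigma'\to O$ as in Proposition \ref{prop:triangle} which factors through $\pi\colon\Sigma'\to\Sigma$. Theorem \ref{C} bounds $\gamma(H\circ\pi)$ for all $\Gamma$-invariant $H$.

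Contractible orbits and the Floer cylinders between them lift to $\Sigma'$. So pull-back and transfer are chain maps between $\CF^*(H)$ and $\CF^*(H\circ\pi)$ which do not raise the level. They take the unit to the unit and to $\deg\pi$ times the unit, respectively. Hence $c(1,H)=c(1,H\circ\pi)$, and likewise for $\overline H$. This shows that $\diam_\gamma(\Sigma/\Gamma)<+\infty$.

Now suppose that $O$ is not a sphere with three cone points. Since $\chi(\Sigma)\le0$, either $O$ has positive genus, or it is a sphere with at least four cone points. In the first case, choose a nonseparating simple closed curve that misses the cone points. In the second, choose a simple closed curve with at least two cone points on each side. In both cases the curve has infinite order in the orbifold fundamental group. In the second case this is because it generates the infinite cyclic edge group of an amalgamated product.

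Take a function of the radial coordinate on a thin annulus around this curve, with compact support and image $[-1,0]$. Let $H$ be its pull-back to $\Sigma$. Every nonconstant periodic orbit of $H$ is noncontractible. By spectrality, for $s\neq0$ the number $-c(1,sH)/s$ is a critical value of $H$. The critical values form a set of measure zero, so by continuity this number is constant on $s>0$ and on $s<0$. Its values for small $|s|$ give
\[
c(1,sH)=s,\qquad c(1,-sH)=0\qquad(s>0).
\]
Thus $\gamma(sH)=|s|$ for all $s$, and the diameter is infinite. \qed

\subsection{Proof of Theorem \ref{A2}}

Proposition \ref{prop:square} and Theorem \ref{C} give $\kappa(1,\Delta_{\ZZ/4})<+\infty$ for a square torus of any area, over any field. For a product of actions, $\Delta_{\Gamma_1\times\Gamma_2}=\Delta_{\Gamma_1}\times\Delta_{\Gamma_2}$ after reordering the factors. The first statement now follows from Lemmas \ref{lem:prod} and \ref{B}.

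For the second, apply the same argument to the covers of Proposition \ref{prop:triangle}. Then descend by pull-back and transfer, as in the proof of Theorem \ref{A1}. \qed

\subsection{Proof of Theorem \ref{D}}

Let $W$ be the expansion at $\rho$ of the disc potential minus its critical value. By a theorem of Smith \cite{Sm21}, valid in every characteristic, the Floer algebra of $(L,\rho)$ is quasi-isomorphic to the endomorphism algebra of the stabilized residue field of $W$. By monotonicity, the Floer algebra over $\Lambda$ is obtained from this one by extending scalars. It is thus quasi-isomorphic to $A_W$.

By Lemma \ref{lem:mf}, the category with the single object $(L,\rho)$ is diagonally generated for the trivial group. Theorem \ref{C} gives a constant $C$ with $c(e,H)+c(e,\overline H)\le C$ for all $H$. The triangle inequality then yields
\[
0\le c(e,H)+c(e,K)-c(e,H\#K)\le c(e,K)+c(e,\overline K)\le C .
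\]
So $c(e,\cdot)$, evaluated on mean-normalized Hamiltonians, is a quasimorphism on $\widetilde{\Ham}(M)$. The Calabi property of its homogenization holds for every idempotent \cite{EP03,EP09}. This proves (1).

For (2) we may take $k$ to be the algebraic closure of $k_0$. Let $S$ be the even quantum cohomology over $k$ at $q=1$. It is graded by $\ZZ/N$, and its degree zero part is $S_0=\QH^0(M;k_0)\otimes k$. The primitive idempotents $e_1,\dots,e_r$ of $\QH^*(M)$ correspond to the $k$-points of $S$.

Since $\QH^0(M;k_0)$ is local, $\operatorname{Gal}(k/k_0)$ acts transitively on the points of $S_0$. The group $\mu_N(k)$ acts on $S$ through the grading. It is transitive on the points above a given point of $S_0$. Indeed, the ratio of two such points on homogeneous elements defines a character of a subgroup of $\ZZ/N$, and this character extends to $\ZZ/N$.

Both groups preserve spectral invariants. The Galois group acts on the coefficients of $\CF^*(H)$, and it commutes with the differential and with $\PSS$. For $\zeta\in\mu_N(k)$, choose $\xi$ with $\xi^2=\zeta$, and multiply each orbit of degree $d\in\ZZ/2N$ by $\xi^d$. This map preserves cocycles, coboundaries and levels, and it induces the action of $\zeta$ on even classes.

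So $c(e_i,H)$ does not depend on $i$. Since $1=\sum e_i$, some $e=e_i$ acts nontrivially on the Floer cohomology of $(L,\rho)$, and $c(1,H)\le c(e,H)$ for all $H$. Part (1) now bounds $\gamma$. \qed

\subsection{Proofs of Corollaries \ref{E} and \ref{F}}

A closed monotone toric manifold is simply connected. Over any field, its quantum cohomology at $q=1$ is the Jacobian ring of the disc potential of its monotone fiber $L$. Under this identification, the idempotent supported at a critical point $\rho$ acts as the unit on the Floer cohomology of $(L,\rho)$; see \cite{EL19,Sm18}. The ring is nonzero and finite-dimensional, so critical points exist and are isolated. Corollary \ref{E} thus follows from Theorem \ref{D}.

For $M=(\CC P^n)^m$, quantum cohomology is generated by the hyperplane classes $h_1,\dots,h_m$, with relations $h_i^{n+1}=q$. Putting $u_i=h_ih_m^{-1}$, we get
\[
\QH^0(M;k_0)=k_0[u_1,\dots,u_{m-1}]/(u_1^{n+1}-1,\dots,u_{m-1}^{n+1}-1).
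\]
If $n+1$ is a power of the characteristic, then $u_i^{n+1}-1=(u_i-1)^{n+1}$ and this ring is local. Corollary \ref{E} gives the finiteness statements of Corollary \ref{F}.

It remains to treat $(S^2)^m$ when $\operatorname{char}k\ne2$. We use the argument known in characteristic zero \cite{ElP10,FOOO12}. The antidiagonal in $S^2\times S^2$ has minimal Maslov number $4$, so its Floer cohomology is nonzero. Its complement contains a monotone torus with disc potential
\[
y+\frac{(1+x)^2}{xy};
\]
see \cite{FOOO12,OU16}. Since $2\ne0$, the point $(x,y)=(1,2)$ is critical, and the torus has nonzero Floer cohomology with this local system.

Taking products with equators gives disjoint monotone Lagrangians $L_1,L_2\subset(S^2)^m$ with nonzero Floer cohomology. Let $H$ be autonomous, with $H=0$ on $L_1$ and $H=-A$ on $L_2$. Lagrangian control gives $c(1,H)\ge A$ and $c(1,\overline H)\ge0$. Hence $\gamma(H)\ge A$ for every $A>0$. \qed

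\begin{thebibliography}{AFOOO26}
\small

\bibitem[AFOOO26]{AFOOO26} M. Abouzaid, K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono. Quantum cohomology and split generation in Lagrangian Floer theory. arXiv:2606.12257.

\bibitem[AS10]{AS10} M. Abouzaid and I. Smith. Homological mirror symmetry for the 4-torus. \emph{Duke Math. J.} 152, 2010.

\bibitem[AACS25]{AACS25} H. Alizadeh, M. S. Atallah, D. Cant and J. Shang. On the spectral diameter of the Grassmannians. arXiv:2512.20125.

\bibitem[ACHL20]{ACHL20} L. Amorim, C.-H. Cho, H. Hong and S.-C. Lau. Big quantum cohomology of orbifold spheres. arXiv:2002.11180.

\bibitem[BFK12]{BFK12} M. Ballard, D. Favero and L. Katzarkov. Orlov spectra: bounds and gaps. \emph{Invent. Math.} 189, 2012.

\bibitem[BCS21]{BCS21} P. Biran, O. Cornea and E. Shelukhin. Lagrangian shadows and triangulated categories. \emph{Ast\'erisque} 426, 2021.

\bibitem[BHS21]{BHS21} L. Buhovsky, V. Humili\`ere and S. Seyfaddini. The action spectrum and $C^0$ symplectic topology. \emph{Math. Ann.} 380, 2021.

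\bibitem[CHL17]{CHL17} C.-H. Cho, H. Hong and S.-C. Lau. Localized mirror functor for Lagrangian immersions, and homological mirror symmetry for $\mathbb P^1_{a,b,c}$. \emph{J. Differential Geom.} 106, 2017.

\bibitem[Dy11]{Dy11} T. Dyckerhoff. Compact generators in categories of matrix factorizations. \emph{Duke Math. J.} 159, 2011.

\bibitem[ElP10]{ElP10} Y. Eliashberg and L. Polterovich. Symplectic quasi-states on the quadric surface and Lagrangian submanifolds. arXiv:1006.2501.

\bibitem[EP03]{EP03} M. Entov and L. Polterovich. Calabi quasimorphism and quantum homology. \emph{Int. Math. Res. Not.}, 2003.

\bibitem[EP08]{EP08} M. Entov and L. Polterovich. Symplectic quasi-states and semi-simplicity of quantum homology. In \emph{Toric topology}, Contemp. Math. 460, 2008.

\bibitem[EP09]{EP09} M. Entov and L. Polterovich. Rigid subsets of symplectic manifolds. \emph{Compos. Math.} 145, 2009.

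\bibitem[EL19]{EL19} J. D. Evans and Y. Lekili. Generating the Fukaya categories of Hamiltonian $G$-manifolds. \emph{J. Amer. Math. Soc.} 32, 2019.

\bibitem[FZ25]{FZ25} Q. Feng and J. Zhang. Spectrally-large scale geometry via set-heaviness. arXiv:2503.14961.

\bibitem[FOOO12]{FOOO12} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono. Toric degeneration and nondisplaceable Lagrangian tori in $S^2\times S^2$. \emph{Int. Math. Res. Not.}, 2012.

\bibitem[FOOO19]{FOOO19} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono. Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory. \emph{Mem. Amer. Math. Soc.} 260, 2019.

\bibitem[Ga13]{Ga13} S. Ganatra. Symplectic cohomology and duality for the wrapped Fukaya category. arXiv:1304.7312.

\bibitem[Ga16]{Ga16} S. Ganatra. Automatically generating Fukaya categories and computing quantum cohomology. arXiv:1605.07702.

\bibitem[JK26]{JK26} H. Jo and J. Kang. Biran decomposition and relative symplectic cohomology. arXiv:2610.01334.

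\bibitem[KS23]{KS23} Y. Kawamoto and E. Shelukhin. Spectral invariants over the integers. arXiv:2310.19033.

\bibitem[KiSh21]{KiSh21} A. Kislev and E. Shelukhin. Bounds on spectral norms and barcodes. \emph{Geom. Topol.} 25, 2021.

\bibitem[LZ18]{LZ18} R. Leclercq and F. Zapolsky. Spectral invariants for monotone Lagrangians. \emph{J. Topol. Anal.} 10, 2018.

\bibitem[LPe12]{LPe12} Y. Lekili and T. Perutz. Arithmetic mirror symmetry for the 2-torus. arXiv:1211.4632.

\bibitem[LPo17]{LPo17} Y. Lekili and A. Polishchuk. Arithmetic mirror symmetry for genus 1 curves with $n$ marked points. \emph{Selecta Math.} 23, 2017.

\bibitem[Ma22]{Ma22} P.-A. Mailhot. The spectral diameter of a Liouville domain. arXiv:2205.04618.

\bibitem[MW18]{MW18} C. Y. Mak and W. Wu. Dehn twist exact sequences through Lagrangian cobordism. \emph{Compos. Math.} 154, 2018.

\bibitem[MWW18]{MWW18} S. Ma'u, K. Wehrheim and C. Woodward. $A_\infty$ functors for Lagrangian correspondences. \emph{Selecta Math.} 24, 2018.

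\bibitem[OU16]{OU16} J. Oakley and M. Usher. On certain Lagrangian submanifolds of $S^2\times S^2$ and $\CC P^n$. \emph{Algebr. Geom. Topol.} 16, 2016.

\bibitem[Oh05]{Oh05} Y.-G. Oh. Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds. In \emph{The breadth of symplectic and Poisson geometry}, Progr. Math. 232, 2005.

\bibitem[Or02]{Or02} D. Orlov. Derived categories of coherent sheaves on abelian varieties and equivalences between them. \emph{Izv. Math.} 66, 2002.

\bibitem[OT09]{OT09} Y. Ostrover and I. Tyomkin. On the quantum homology algebra of toric Fano manifolds. \emph{Selecta Math.} 15, 2009.

\bibitem[Sa21]{Sa21} F. Sanda. Computation of quantum cohomology from Fukaya categories. \emph{Int. Math. Res. Not.}, 2021.

\bibitem[Sch00]{Sch00} M. Schwarz. On the action spectrum for closed symplectically aspherical manifolds. \emph{Pacific J. Math.} 193, 2000.

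\bibitem[Sc78]{Sc78} P. Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc.} 17, 1978.

\bibitem[Se08]{Se08} P. Seidel. \emph{Fukaya categories and Picard--Lefschetz theory}. European Mathematical Society, 2008.

\bibitem[Se11]{Se11} P. Seidel. Homological mirror symmetry for the genus two curve. \emph{J. Algebraic Geom.} 20, 2011.

\bibitem[Sh16]{Sh16} N. Sheridan. On the Fukaya category of a Fano hypersurface in projective space. \emph{Publ. Math. IH\'ES} 124, 2016.

\bibitem[Shk13]{Shk13} D. Shklyarov. Hirzebruch--Riemann--Roch-type formula for DG algebras. \emph{Proc. London Math. Soc.} 106, 2013.

\bibitem[Sm18]{Sm18} J. Smith. Generating the Fukaya categories of compact toric varieties. arXiv:1804.06386.

\bibitem[Sm21]{Sm21} J. Smith. Superfiltered $A_\infty$-deformations of the exterior algebra, and local mirror symmetry. \emph{J. London Math. Soc.} 104, 2021.

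\bibitem[Sp09]{Sp09} D. Speyer. Powers of Coxeter elements in infinite groups are reduced. \emph{Proc. Amer. Math. Soc.} 137, 2009.

\bibitem[Su24]{Su24} Y. Sun. Spectral diameter of negatively monotone manifolds. arXiv:2410.21416.

\bibitem[Ta10]{Ta10} R. Takahashi. Classifying thick subcategories of the stable category of Cohen--Macaulay modules. \emph{Adv. Math.} 225, 2010.

\end{thebibliography}

\end{document}
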